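# Phase boundaries in Toom's model with biased noise and their hydrodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Toom's north-east-center majority automaton keeps two stable phases even when its noise favors one of them. We fix small, strongly biased error rates, which may both be positive, and rescale space and time by the same factor. We prove that the boundary between the phases stays sharp and moves deterministically, as a level set of the viscosity solution of an equation $u_t=w(-Du)$ with $w$ neither convex nor concave. In particular, the lifetime of a convex droplet of size $n$, divided by $n$, converges to a constant. The results hold in every dimension $d\ge2$. The case of comparable error rates remains open.

## 1 Introduction

Toom's model is a probabilistic cellular automaton on $\{0,1\}^{\mathbb Z^2}$. At each step, every cell takes the majority of itself and its northern and eastern neighbors. The outcome is then overwritten by $1$ with probability $q$ and by $0$ with probability $p$. Toom [18] proved that when $p$ and $q$ are small there are two stable phases, one of mostly ones and one of mostly zeros. In contrast with the Ising model, no symmetry between the two states is needed.

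Bennett and Grinstein [4] explained this through the motion of phase boundaries. In their picture a flat boundary travels at a speed that depends on its orientation, and these speeds make a droplet of either phase disappear in a time proportional to its size. We know of no published proof that the speeds exist for fixed $p,q>0$. This paper proves that they do when $q$ is small and $p$ is at most a fixed power of $q$. It also proves that they govern boundaries of arbitrary shape, through the equation
$$u_t=w(-Du).\tag{1.1}$$

Earlier rigorous work mostly concerns the phases themselves. Other proofs of stability are in [5, 12, 17], and exponential relaxation is proved in [7]. The interface has been studied in the limit of vanishing noise, where Derrida, Lebowitz, Speer and Spohn [8] reduced it to a one-dimensional particle system; see also [1, 6].

Limits to geometric motions are known for spin systems whose interaction range or stirring rate diverges [10, 15]. For a fixed local rule, Rezakhanlou [16] and Zhang [19] obtained Hamilton–Jacobi limits with nonconvex Hamiltonians. Their interfaces are height functions, and hence sharp by construction. The closest result to ours is that of Gravner and Griffeath [14]. They constructed half-space velocities for random monotone automata in which ones appear only by contact and never die, and in which a finite seed can fill space. They left the dynamics in which ones can die as a challenge. Toom's model has none of these three properties.

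There are two obstacles. First, the pure phase of ones has a guaranteed speed, but it might sometimes travel faster, and the usual martingale and subadditivity arguments are unavailable. We work in directions where the guaranteed speed is touched from below by a paraboloid. There a shallow bump on the front decays so slowly that occasional overshoots would add up to a larger guaranteed speed, which is absurd.

Second, a layer belonging to neither phase might open between them. This is where the bias enters. The noiseless rule preserves connectivity, and a bias toward ones thickens connected sets, as Gács [11] showed for a deterministic variant of the rule. We use the thickening to build an auxiliary evolution that agrees with the true one outside a sparse set and in which no connection is ever cut. It turns any influence far ahead of the front into an overshoot of the pure phase.

Section 2 defines the model and collects lemmas on sparse sets, and Section 3 states the result. Section 4 constructs the guaranteed speeds, and Section 5 relates them to (1.1). Sections 6 and 7 remove the two obstacles and finish the proof. Section 8 discusses what is left open.

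## 2 General setup

### 2.1 The automaton

Fix $d\ge2$. Constants $C$ depend only on $d$, and "w.h.p." means with probability tending to one.

A *site* is a point $x=(x_0,\dots,x_d)\in\mathbb Z^{d+1}$. Its *time* is $t(x)=\sum_i x_i$ and its *position* is $X(x)=-(x_1,\dots,x_d)$. We also write $x=(X,t)$. A *layer* is the set of sites with a given time. Sites are ordered coordinatewise, $|x|$ is the $\ell^1$ norm, and $A^{(r)}$ is the closed $r$-neighborhood of a set $A$ of sites. For positions we use the Euclidean norm $\|X\|$ and closed balls $B(X,r)$.

The *parents* of $x$ are the sites $x-e_i$, $0\le i\le d$. In a *directed path*, each site is followed by one of its parents. Two sites are *adjacent* if they differ by some $e_i-e_j$ with $i\ne j$. Distinct children of a site are adjacent, and adjacent sites $x,y$ have the common child $x\vee y$.

Independently, each site is marked $+$ with probability $q$, marked $-$ with probability $p$, and otherwise left unmarked. A *trajectory* $\eta$ started at time $t_0$ has arbitrary values in $\{0,1\}$ on that layer. At later sites:

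- $\eta(x)=1$ if $x$ is marked $+$, and $\eta(x)=0$ if $x$ is marked $-$;
- if $x$ is unmarked, then $\eta(x)=1$ exactly when at least two parents have value $1$.

For $d=2$ this is Toom's model. All trajectories use the same marks. The first lemma is immediate from the rule.

**Lemma 2.1 (Monotonicity).** *If $\eta\le\eta'$ on $B(X,r)$ at time $t$, then $\eta\le\eta'$ at $(X,t+r)$. A site later than both starting times at which $\eta<\eta'$ is unmarked and has a parent at which $\eta<\eta'$.*

For $A\subset\mathbb R^d$, let $\eta^{A,t_0}$ start from the indicator of $A$ at time $t_0$. Write $\eta^{+,t_0}$ and $\eta^{-,t_0}$ for $A=\mathbb R^d$ and $A=\emptyset$, and omit $t_0$ when it is $0$. The monotone limits
$$\xi^\pm=\lim_{t_0\to-\infty}\eta^{\pm,t_0}$$
obey the rule at every site. They are the two stationary phases.

### 2.2 Sparse sets

The lemmas below are a version of the multiscale approach to stability in [5, 9, 12].

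A *sparse family* is a sequence $(A_k,r_k)_{k\ge0}$ with $r_{k+1}\ge r_k^{1.1}$, such that any two sites of $A_k$ are at distance at most $r_k$ or at least $r_k^{1.1}$. For large $r_0$, each $A_k$ therefore splits into *islands* of diameter at most $r_k$.

A *frame* $f=(f_0,\dots,f_d)$ is either the standard basis or, for some index $i$, the basis
$$f_i=e_i,\qquad f_j=e_j-e_i\quad(j\ne i).\tag{2.1}$$
The $f$-parents of $x$ are the sites $x-f_j$, and an $f$-path steps from each site to an $f$-parent. The *$f$-closure* of a set is its smallest superset that contains $x$ whenever it contains two $f$-parents of $x$. The frame is the standard one unless we say otherwise.

**Lemma 2.2 (Counting).** *Let $\lambda\ge1$ and $r_0^{0.1}\ge4\lambda$. An $f$-path with $n$ sites has at most $C\lambda(nr_0^{-0.1}+r_m)$ sites in $\bigcup_{k\le m}A_k^{(\lambda r_k)}$.*

*Proof.* The distance between two sites of the path is within a factor $2$ of the number of steps between them. So the $\lambda r_k$-neighborhood of an island of $A_k$ contains at most $C\lambda r_k$ sites of the path. These neighborhoods are at least $r_k^{1.1}/2$ apart, so the path meets at most $1+4nr_k^{-1.1}$ of them. Now sum over $k\le m$. ∎

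**Lemma 2.3 (Erosion).** *Let $K=12(d+1)$. If $r_0$ is large enough in terms of $d$, the $f$-closure of $\bigcup_k A_k$ lies in $\bigcup_k A_k^{(Kr_k)}$.*

*Proof.* Let $W$ be the $f$-closure of $\bigcup_{j<k}A_j$, and assume inductively that $W\subset\bigcup_{j<k}A_j^{(Kr_j)}$. Let $I$ be an island of $A_k$ and $W_I$ the $f$-closure of $W\cup I$. Write $c_i$ for the coordinates in the frame, and $h=\sum_i c_i$. The set $W\cup\{h\ge\min_I h\}$ is closed, so $h$ is bounded below on $W_I\setminus W$.

A site of $W_I\setminus(W\cup I)$ has two $f$-parents in $W_I$ and at most one in $W$. Hence, for $x\in W_I\setminus W$ and each $i$, there is an $f$-path in $W_I\setminus W$ from $x$ to $I$ that takes the step $-f_i$ only from sites with an $f$-parent in $W$. Let $n$ be the greatest length of these $d+1$ paths, and fix $y\in I$. Lemma 2.2 gives
$$c_i(x-y)\le r_k+C(nr_0^{-0.1}+r_{k-1})\le 2r_k+\frac n{2(d+1)},$$
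with $r_{-1}=0$. Summing over $i$ and using $h(x-y)\ge n-(d+1)r_k$, we get $n\le6(d+1)r_k$. Thus $W_I\setminus W\subset I^{(Kr_k)}$.

The sets $W_I\setminus W$ for different islands are too far apart to contain $f$-parents of the same site. So their union with $W$ is closed, which completes the induction. An increasing union of closed sets is closed, and the lemma follows. ∎

Put $\gamma=24(d+1)$ and $\ell_{k+1}=\ell_k^{3/2}$. Here $\ell_0$ depends only on $d$ and is large enough for the finitely many applications of the two lemmas below. The next statement is proved in Appendix A.

**Lemma 2.4 (Decomposition).** *Let $F$ be a random set of sites and $k_0\ge0$. Suppose that any $m$ sites at mutual distances greater than $\ell_{k_0}/3$ all lie in $F$ with probability at most $\ell_{k_0}^{-\gamma m}$. Then almost surely $F=\bigcup_{k\ge k_0}E_k$, where any two sites of $E_k$ are at distance at most $\ell_k$ or more than $\ell_{k+1}/4$, and $\mathbb P(x\in E_k)\le\ell_k^{-\gamma}$.*

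In particular $(E_k,\ell_k)_{k\ge k_0}$ is a sparse family. Call $F$ *$T$-good* if no $E_k$ with $\ell_k>\sqrt T$ comes within distance $\ell_k^4$ of the origin. This fails with probability at most $CT^{-10(d+1)}$. When it holds, these $E_k$ are at distance more than $\ell_k^2$ from the ball $\{|x|\le T^{3/2}\}$. They can then be ignored when we apply Lemma 2.2 inside that ball.

### 2.3 The two phases

From now on $p,q\le\ell_0^{-\gamma}$, so Lemma 2.4 applies with $k_0=0$ to the marks of either sign.

**Lemma 2.5 (Stability).** *For every site $x$ and $r\ge1$,*
$$\mathbb P\big(\eta^{\pm,t(x)-r}(x)\ne\xi^\pm(x)\big)\le Cr^{-10(d+1)}.$$
*Moreover, as $r\to\infty$, w.h.p. $\xi^+\ne\xi^-$ somewhere on a given directed path of $r$ sites.*

*Proof.* Since $d\ge2$, an unmarked zero has at least two zero parents. So the zeros of $\eta^{+,t_0}$, and hence those of $\xi^+$, lie in the closure of the $-$ marks. Likewise the ones of $\xi^-$ lie in the closure of the $+$ marks.

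Suppose both sets of marks are $r$-good and $r$ is large. By Lemmas 2.2 and 2.3, each closure covers at most a quarter of any directed path of $r$ sites from the origin. This proves the second claim. It also proves the first, because by Lemma 2.1 a disagreement at the origin would give such a path inside one of the closures. ∎

## 3 The main result

**Theorem 3.1.** *For every $d\ge2$ there are $q_0,\kappa>0$ with the following property. If $0<q\le q_0$ and $0\le p\le q^\kappa$, there is a Lipschitz function $w:\mathbb R^d\to\mathbb R$, positively homogeneous of degree one, for which the following limit holds.*

*Let $g$ be uniformly continuous and let $u$ be the viscosity solution of (1.1) with $u(\cdot,0)=g$. Let $\eta_n$ start at time $0$ with value $1$ where $g(X/n)>0$ and value $0$ where $g(X/n)<0$. Then for all compact sets $\mathcal K^\pm\subset\{(X,t):t>0,\ \pm u(X,t)>0\}$,*
$$\lim_{n\to\infty}\mathbb P\big(\eta_n=\xi^+\text{ on }n\mathcal K^+\ \text{ and }\ \eta_n=\xi^-\text{ on }n\mathcal K^-\big)=1.$$

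So, away from the set $\{u=0\}$, the process agrees site by site with a stationary phase. Taking $g(X)=-\nu\cdot X$ shows that a flat boundary with unit normal $\nu$ moves at speed $w(\nu)$, and that its width at time $t$, in a window of size $O(t)$, is $o(t)$.

**Corollary 3.2.** *Under the same assumptions, let $A$ be a bounded open convex set containing the origin. Let $\tau_n$ be the first time at which $\eta^{nA}=\eta^-$ on a whole layer. Then $\tau_n/n$ converges in probability to a constant in $(0,\infty)$.*

## 4 The speed of a pure phase

Sections 4 to 6 use the rule only through Lemmas 2.1 and 2.5. They need no bias, and they remain true with the roles of $0$ and $1$ exchanged.

### 4.1 Restarting

Call $\eta$ *high* at $x$ if $\eta(x)\ge\xi^+(x)$. By Lemma 2.1, this property passes from $B(X,r)$ at time $t$ to the site $(X,t+r)$.

**Lemma 4.1 (Restart).** *Let $\eta$ start no later than $t-r$, and suppose $\eta^{+,t-r}=\xi^+$ at $x=(X,t)$. If $\eta$ is high at $x$, or if $\operatorname{dist}(X,A)>r$, then $\eta(x)\ge\eta^{A,t-r}(x)$.*

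*Proof.* In the first case $\eta\ge\xi^+=\eta^{+,t-r}\ge\eta^{A,t-r}$ at $x$. In the second, $\eta^{A,t-r}=\eta^{-,t-r}\le\eta$ at $x$. ∎

At scale $T$ we always take $r=\lceil\sqrt T\rceil$. The hypothesis $\eta^{+,t-r}(x)=\xi^+(x)$ then fails with probability at most $CT^{-5(d+1)}$, so w.h.p. it holds throughout any given region of diameter $O(T)$. Thus, in such a region, a trajectory that is high near $A$ dominates a fresh trajectory started from $A$.

### 4.2 A finite-size criterion

For a unit vector $\nu$, let $H_\nu=\{\nu\cdot X\le0\}$. Let $\mathcal E(\nu,c,T)$ be the event that
$$\eta^{H_\nu}=\eta^+\quad\text{at time }T\text{ on }\{\nu\cdot X\le cT\}\cap B(0,3T).$$
It depends only on marks with times in $(0,T]$. Let $\pi(\nu,c,T)$ be the probability that it fails, and define
$$w(\nu)=\sup\{c:\pi(\nu,c,T)\to0\text{ as }T\to\infty\}.$$
By Lemmas 2.1 and 2.5, $|w(\nu)|\le1$.

We will use the following *covering property*. Let $|c|\le2$, $b\in\mathbb R$, $R\ge1$ and $T\ge C$, and let $B$ be a ball of radius $RT$. Then at most $CR^d$ spatial translates of $\mathcal E(\nu,c,T)$ together imply
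$$\eta^{\{\nu\cdot X\le b\}}=\eta^+\quad\text{at time }T\text{ on }\{\nu\cdot X\le b+cT-d\}\cap B.\tag{4.1}$$
Indeed, take a grid of mesh $T/(2d)$ in $\{\nu\cdot Y\le b-d/2\}$, aligned with the boundary, and round it to integer points. For each $X$ in (4.1), one of the resulting points $Y$ satisfies $\nu\cdot X-cT\le\nu\cdot Y\le b$ and $\|X-cT\nu-Y\|\le T$. The translate by $Y$ handles $X$.

Inside $B(0,4T)$, the half-space $H_{\nu'}$ contains $\{\nu\cdot X\le-4T\|\nu-\nu'\|\}$. So (4.1) gives $w(\nu')\ge w(\nu)-8\|\nu-\nu'\|$. We extend $w$ to a positively homogeneous Lipschitz function on $\mathbb R^d$.

**Proposition 4.2.** *There is $C_0=C_0(d)$ such that, for integers $M\ge C_0$ and $T\ge4M^4$ and for $c\le2$,*
$$\pi(\nu,c,T)\le M^{-2d-3}\quad\Longrightarrow\quad w(\nu)\ge c-C_0/M.$$

*Proof.* We first show that, for $|c|\le2$, $T\ge C$, $2\le M\le\sqrt T$ and $MT\le T'<(M+1)T$,
$$\pi(\nu,c-C/M,T')\le CM^{2d+2}\pi(\nu,c,T)^2+CT^{-3d-3}.\tag{4.2}$$
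Let $\eta=\eta^{H_\nu}$ and $t_j=j(T-r)$, and work inside the cone $\|X\|\le4T'-t$. At a cost of $CT^{-3d-3}$ in probability, assume the hypothesis of Lemma 4.1 throughout the cone at the times $t_1+r,\dots,t_M+r$ and $T'$.

For $0\le j<M$, say that stage $j$ *succeeds* if the events giving (4.1), shifted to start at time $t_j$, hold for $B=B(0,4T')$ and for each of the values
$$b=j(cT-2r)-3iT,\qquad i=0,1,2.$$
A stage fails with probability at most $CM^d\pi(\nu,c,T)$, and nonconsecutive stages are independent. So, outside an event bounded by the first term in (4.2), at most two stages fail.

Suppose that $\eta\ge\eta^{\{\nu\cdot X\le b_j\},t_j}$ from time $t_j+r$ on. This is true for $j=0$ with $b_0=0$. At time $t_j+T=t_{j+1}+r$, the trajectory $\eta$ is then high on $\{\nu\cdot X\le b_j-T\}$. If stage $j$ succeeds, it is high on $\{\nu\cdot X\le b_j+cT-d\}$. By Lemma 4.1 we may continue with $b_{j+1}=b_j+cT-2r$ after a success, and with $3T$ less after a failure.

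Hence $\eta$ is high on $\{\nu\cdot X\le M(cT-2r)-6T\}$ at time $t_M+r$. Since $Mr\le2T$, it is high on $\{\nu\cdot X\le cT'-CT\}$ at time $T'$. There $\eta\le\eta^+=\xi^+$, and (4.2) follows.

To prove the proposition we may assume $c\ge-1$. Put $M_j=2^jM$, $T_0=T$, $T_{j+1}=M_jT_j$, $c_0=c$ and $c_{j+1}=c_j-C/M_j$. For large $C_0$ we have $|c_j|\le2$ and $T_j\ge4M_j^4$, and (4.2) gives $\pi(\nu,c_j,T_j)\le M_j^{-2d-3}$ by induction.

For $T_{j+1}\le T'<T_{j+2}$, apply (4.2) at scale $T_j$ with the multiplier $\lfloor T'/T_j\rfloor\in[M_j,2M_j^2]$. It gives $\pi(\nu,c_{j+1},T')\le CM_j^{-2}$, which tends to $0$. So $w(\nu)\ge\lim_j c_j=c-2C/M$. ∎

## 5 Viscosity solution

A lower semicontinuous function $\chi$ is a *viscosity supersolution* of (1.1) if $\varphi_t\ge w(-D\varphi)$ at every local minimum of $\chi-\varphi$ with $t>0$, for every smooth $\varphi$. Subsolutions are defined symmetrically, and a solution is both. We use three standard facts, valid because $w$ is Lipschitz and homogeneous [2, 13]:

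1. Uniformly continuous initial data have a unique uniformly continuous solution.
2. A continuous nondecreasing function of a subsolution is a subsolution.
3. If a bounded uniformly continuous subsolution lies below a bounded lower semicontinuous supersolution at time $0$, it does so at all times.

We pass from flat to curved boundaries by replacing a test function with its tangent plane, as in [3] and, for random height functions, [16, 19].

**Proposition 5.1.** *Let $u$ be a uniformly continuous subsolution of (1.1), and let $\eta_n$ start at time $0$ from the indicator of $\{u(X/n,0)>0\}$. For every compact $\mathcal K\subset\{u>0,\ t>0\}$, w.h.p. $\eta_n=\xi^+$ on $n\mathcal K$.*

*Proof.* By Lemma 2.5 it suffices to show that $\eta_n$ is high on $n\mathcal K$ w.h.p. Fix $\nu$, $Y\in\mathbb R^d$, $t,\tau>0$ and $-2<c<w(\nu)$. By Lemma 4.1 and (4.1), the following implication holds w.h.p.

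$(*)$ If $\eta_n$ is high at time $\lfloor nt\rfloor$ on $n\big(Y+(H_\nu\cap B(0,5\tau))\big)$, then it is high at time $\lfloor n(t+\tau)\rfloor$ on $n\big(Y+(\{\nu\cdot X\le c\tau\}\cap B(0,2\tau))\big)$.

Choose a countable dense set of these parameters. By Borel–Cantelli, any subsequence has a further subsequence along which, almost surely, each instance of $(*)$ holds eventually. Fix such a subsequence and realization.

Let $\Omega$ be the set of points with $t>0$ that have a neighborhood $U$ such that $\eta_n$ is eventually high on $nU$. Add to $\Omega$ the points $(X,0)$ with $u(X,0)>0$. By Lemma 2.1 this set is open in $\mathbb R^d\times[0,\infty)$, so its indicator $\chi$ is lower semicontinuous. We claim that $\chi$ is a supersolution.

Let $\chi-\varphi$ have a local minimum at $(X_1,t_1)$ with $t_1>0$, and normalize $\varphi(X_1,t_1)=0$. If this point is in $\Omega$, the first derivatives of $\varphi$ vanish and there is nothing to prove. Otherwise $\Omega$ contains all nearby points where $\varphi>0$. Suppose that $\varphi_t<w(-D\varphi)$ at $(X_1,t_1)$.

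If $D\varphi=0$, then $\varphi_t<0$. For small $\tau$ we have $\varphi>0$ on $B(X_1,2\tau)$ at time $t_1-\tau$. Lemma 2.1 then puts $(X_1,t_1)$ in $\Omega$, a contradiction.

If $D\varphi\ne0$, put $\nu=-D\varphi/\|D\varphi\|$ and $c_1=\varphi_t/\|D\varphi\|$. Choose $\max(c_1,-2)<c_2<c<w(\nu)$, and set $Y=X_1-c_2\tau\nu$ and $t=t_1-\tau$. On the first set in $(*)$, at time $t$,
$$\varphi\ge\|D\varphi\|(c_2-c_1)\tau-O(\tau^2)>0$$
for small $\tau$. The second set in $(*)$ has $X_1$ in its interior. Both facts persist when we move the parameters slightly into the dense set, with $t+\tau$ just below $t_1$. Then $(*)$ and Lemma 2.1 again put $(X_1,t_1)$ in $\Omega$. This proves the claim.

Facts 2 and 3 give $\min(u_+,1)\le\chi$, so $\mathcal K\subset\Omega$. By compactness, $\eta_n$ is eventually high on $n\mathcal K$. Since the first subsequence was arbitrary, the proposition follows. ∎

## 6 No overshoot

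Call a unit vector $\nu$ *regular* if there are $v\in\mathbb R^d$ and $\Lambda>0$ such that $v\cdot\nu=w(\nu)$ and
$$w(\theta)\ge v\cdot\theta-\Lambda\|\theta-\nu\|^2\quad\text{for all }\theta.\tag{6.1}$$
Regular directions are dense. Indeed, for a unit vector $\nu_0$ and large $\Lambda$, the function $w(\theta)+\Lambda\|\theta-\nu_0\|^2$ has a minimizer $\theta_*$ near $\nu_0$. A paraboloid touches $w$ from below at $\theta_*$, and homogeneity shows that $\theta_*/\|\theta_*\|$ is regular.

**Proposition 6.1.** *Let $\nu$ be regular, $\nu\cdot Y=w(\nu)$ and $\rho>0$. Let $\mathcal A$ be the event that $\eta^{H_\nu}=\eta^+$ on $B(TY,\rho T)$ at time $T$. Then $\mathbb P(\mathcal A)\to0$ as $T\to\infty$.*

*Proof.* Suppose that $\mathbb P(\mathcal A)\ge\alpha>0$ along a sequence of values of $T$. All limits below are taken along it. Write $\eta=\eta^{H_\nu}$, fix a large integer $L$, and put $\delta=L^{-2}$. By Proposition 5.1,
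$$\text{w.h.p. }\eta\text{ is high on }T\mathcal K,\text{ for each compact }\mathcal K\subset\{\nu\cdot X<w(\nu)t,\ t>0\}.\tag{6.2}$$

Fix $y\perp\nu$ and an integer $2\le j<L$. Let $\mathcal A_{j,y}$ be the translate of $\mathcal A$ by $(j-1)T$ in time, and in space by an integer vector nearest to $T(jv+y-Y-\rho\nu/10)$. Its initial half-space lies $\rho T/10+O(1)$ behind the boundary in (6.2), so Lemma 4.1 applies. Up to an event of vanishing probability, $\mathcal A_{j,y}$ therefore implies
$$\eta\text{ is high at time }jT\text{ on }TB(jv+y,\,4\rho/5).\tag{6.3}$$

We show that a thin slice of this gain survives until time $LT$. Let $\beta:\mathbb R^d\to[0,1]$ be smooth and constant in the direction $\nu$. Take it equal to $1$ within distance $\rho/4$ of the line $\mathbb R\nu$, and to $0$ beyond distance $\rho/2$. With $\Lambda'=\Lambda\sup\|D\beta\|^2$, define
$$\psi(X,t)=\delta\beta(X-tv-y)-\nu\cdot(X-tv)-\Lambda'\delta^2(t-j)-\delta/4.$$
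Then $-D\psi=\nu-\delta D\beta$ and $\psi_t=v\cdot(-D\psi)-\Lambda'\delta^2$. By (6.1), $\psi$ is a subsolution.

A point with $\psi(X,j)>0$ either satisfies $\nu\cdot X\le jw(\nu)-\delta/4$ or lies in $B(jv+y,\rho/2+\delta)$. By (6.2), (6.3) and Lemma 4.1, we may restart from $T\{\psi(\cdot,j)>0\}$. For $L>4\Lambda'$, the function $\psi(\cdot,L)$ is positive on
$$Q_y=\{X\in B(0,3L):\ \nu\cdot X\le Lw(\nu)+\delta/2,\ \ \beta(X-Lv-y)=1\}.$$
By Proposition 5.1, up to an event of vanishing probability, $\mathcal A_{j,y}$ implies that $\eta$ is high on $TQ_y$ at time $LT$.

For fixed $y$, the events $\mathcal A_{j,y}$ use disjoint time intervals, so they are independent. Also, $O(L^{d-1})$ of the sets $Q_y$ cover $\{\nu\cdot X\le Lw(\nu)+\delta/2\}\cap B(0,3L)$. Together with Lemma 2.5, this gives
$$\limsup_T\ \pi\big(\nu,\,w(\nu)+\tfrac12L^{-3},\,LT\big)\le O(L^{d-1})(1-\alpha)^{L-2}.$$
For large $L$, Proposition 4.2 applies with $M=L^4$. It yields $w(\nu)\ge w(\nu)+\frac12L^{-3}-C_0L^{-4}$, which is false. ∎

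## 7 Sharpness of the boundary

Fix $\nu$ and write $\eta=\eta^{H_\nu}$. Let $O_t$ be the set of its ones in layer $t$. For a subset $A$ of a layer, let $\Phi A$ be the set of sites with at least two parents in $A$. Thus $\Phi$ is one noiseless step. Put
$$s=\lceil q^{-2}\rceil,\qquad S=(d+1)(s+1),\qquad\kappa=100\gamma.$$
We assume that $q>0$ is small enough in terms of $d$, and that $p\le q^\kappa$.

### 7.1 Bad sites

Let $\Delta(x)=\{y\le x:t(y)\ge t(x)-s\}$. A site $x$ with $t(x)>s$ is *stalled* if $\eta(x)=0$, there is no $-$ mark in $\Delta(x)$, and some parent of $x$ lies in $\Phi^sO_{t(x)-s-1}$. A site of positive time is *bad* if it is stalled or marked $-$.

**Lemma 7.1.** *Any $m$ sites at mutual distances greater than $2s$ are all bad with probability at most $\big(p+(d+1)(1-q)^s\big)^m$.*

*Proof.* Condition on $O=O_{t(x)-s-1}$, and suppose $x-e_i\in\Phi^sO$. A site of $\Phi A$ has two parents in $A$, so we can always avoid the step $-e_i$. This gives a directed path $y^0=x-e_i,y^1,\dots,y^s$, determined by $O$, with $y^j\in\Phi^{s-j}O$ and with constant $i$-th coordinate.

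If $\Delta(x)$ has no $-$ mark, all the $y^j$ are ones. If in addition some $y^j+e_i$ is marked $+$, then $y^{j-1}+e_i$ has two parents equal to one, and so on, until we reach $\eta(x)=1$. So, given $O$, the site $x$ is stalled with probability at most $(d+1)(1-q)^s$.

Now let $x$ be a latest one of the $m$ sites. The marks in $\Delta(x)$ affect neither $O$ nor the badness of the other sites. Induction on $m$ finishes the proof. ∎

Let $k_0$ be the least index with $\ell_{k_0}\ge s^{30}$. Then $\ell_{k_0}\le s^{45}$, and $p+(d+1)(1-q)^s\le s^{-45\gamma}$ for small $q$. So Lemma 2.4 decomposes the bad set as $\bigcup_{k\ge k_0}E_k$.

Let $V$ be the closure of the bad set. It contains the zeros of $\eta^+$, and by Lemma 2.3 it lies in $\bigcup_kE_k^{(K\ell_k)}$. A site is *clean* if its distance to $V$ exceeds $S$. To every other site we assign a *rank*, namely an index $k$ for which it lies in $E_k^{(2K\ell_k)}$.

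Consider sites $b_0\ge b_1\ge\dots\ge b_{m-1}$ whose times decrease in steps of $S$. They lie on a directed path of at most $mS$ sites. Suppose $h$ of them are not clean, all with rank at most $k$. Lemma 2.2 gives
$$h\le C(mSs^{-3}+\ell_k)\le\frac m{2(S+1)}+C\ell_k.\tag{7.1}$$

**Lemma 7.2 (Thickening).** *Let $y\in\Phi^{(d+1)s}O_t$, and let $z\ge0$ be an integer vector with $|z|\le d+1$. If no site $x\le y+z$ with $t(x)>t$ is bad, then $\eta(y+z)=1$.*

*Proof.* Inside the set $\{x\le y+z\}$, and for $\tau\ge t$, we have
$$O_{\tau+1}\supset\Phi O_\tau,\qquad O_{\tau+s+1}\supset\Phi^sO_\tau+e_i\quad\text{for every }i.$$
This set contains the parents of its sites, so the inclusions can be composed. Use the second one $z_i$ times for each $i$, and the first one $(d+1-|z|)s$ times. The claim follows because $\Phi$ commutes with translations. ∎

### 7.2 An auxiliary evolution

With $\mathbf 1=(1,\dots,1)$, define
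$$GA=\Phi^{(d+1)s}A+\mathbf 1.$$
This monotone map takes subsets of layer $t$ to subsets of layer $t+S$.

Call $b$ a *true zero* if $\eta(b)=0$ and $\eta^+(b)=1$. Every zero of $\eta$ outside $V$ is a true zero. By Lemma 2.1, a true zero of positive time has a parent that is a true zero.

**Lemma 7.3 (Pursuit).** *Let $A$ lie in a layer $t\ge0$, let $a\in GA$, and let $b$ be a true zero in layer $t+S$. There are $a'\in A$ and a true zero $b'\le b$ in layer $t$ with $|a'-b'|\le|a-b|+2S$. If $b$ is clean, they can be chosen with $|a'-b'|=\max(|a-b|-2,0)$.*

*Proof.* For the first claim, take any $a'\le a$ in $A$ and any true zero $b'\le b$ in layer $t$.

Now let $b$ be clean. If $a=b$, put $z=\mathbf 1$. Otherwise choose $i,j$ with $b_i>a_i$ and $b_j<a_j$, and put $z=\mathbf 1+e_i-e_j$. The sites $a-\mathbf 1$ and $b-z$ are at the required distance. The first lies in $\Phi^{(d+1)s}A$. By Lemma 7.2, the second does not lie in $\Phi^{(d+1)s}O_t$.

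A site of $\Phi^nA$ has at least two parents in $\Phi^{n-1}A$. A site of the same layer outside $\Phi^nO_t$ has at most one parent in $\Phi^{n-1}O_t$. So the two sites can step back in a common direction while keeping these properties. Repeating this, we reach $a'\in A$ and $b'\notin O_t$, with the same difference. Finally $b'\notin V$ because $b$ is clean, so $b'$ is a true zero. ∎

Let $Z=\bigcup_kE_k^{(\ell_k^{1.1})}$, which contains $V$. For $t=0,S,2S,\dots$, define
$$\zeta_0=O_0\setminus Z,\qquad\zeta_{t+S}=G\zeta_t\cup(O_{t+S}\setminus Z).$$
No site of $G\zeta_t$ is ever removed by an error. Even so, $\zeta$ stays close to $\eta$.

**Lemma 7.4.** *No $\zeta_t$ contains a true zero. Consequently $\zeta_t\setminus Z=O_t\setminus Z$.*

*Proof.* Suppose that $a_0=b_0\in\zeta_t$ is a true zero. As long as $t-jS>0$ and $a_j\in G\zeta_{t-(j+1)S}$, apply Lemma 7.3 to $(a_j,b_j)$ to obtain $(a_{j+1},b_{j+1})$.

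We claim that $a_j\ne b_j$ implies $a_j\in Z$. Let $j-m$ be the last earlier index at which the two sites coincide. Let $h$ be the number of sites among $b_{j-m},\dots,b_{j-1}$ that are not clean. Then
$$0<|a_j-b_j|\le2Sh-2(m-h),$$
so $h\ge1$ and $m<(S+1)h$. Let $k$ be the largest rank among these $h$ sites. By (7.1), $m\le CS\ell_k$. The distance from $a_j$ to $E_k$ is therefore at most
$$3Sm+2K\ell_k\le CS^2\ell_k\le\ell_k^{1.1},$$
where we used $\ell_k^{0.1}\ge s^3$. This proves the claim.

Thus each $a_j$ is a zero of $\eta$ or lies in $Z$. In neither case does it belong to $O_{t-jS}\setminus Z$. Since it belongs to $\zeta_{t-jS}$, we must have $t-jS>0$ and $a_j\in G\zeta_{t-(j+1)S}$. So the construction never stops, which is impossible. ∎

### 7.3 Connections

A *chain* is a finite sequence of sites in one layer, each adjacent to the next. A site is a *descendant* of $x$ if a directed path of ones of $\eta$ leads from it to $x$.

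**Lemma 7.5.** *Let $P$ be a chain from $x$ to $y$ in layer $t$, with $|x-y|>2S$.*

1. *The set $GP$ contains a chain from some $x^*\ge x$ to some $y^*\ge y$.*
2. *Suppose also that $P\subset\zeta_t$ and $\operatorname{dist}(x,Z)>2S$. Then each descendant of $x$ in layer $t+S$ is joined to $x^*$ by a chain of descendants of $x$ contained in $\zeta_{t+S}$.*

*Proof.* The common children of consecutive sites of $P$ lie in $\Phi P$. Two successive ones share a parent, so they are equal or adjacent. They therefore form a chain from a child of $x$ to a child of $y$. Repeat this $(d+1)s$ times, during which the endpoints stay distinct, and translate by $\mathbf 1$. This proves the first claim.

For the second, all sites below $x^*$ with time at least $t$ are within distance $2S$ of $x$. They are not bad, and by Lemma 7.4 those in $P$ are ones. Hence the initial sites of the successive chains form a directed path of ones from $x^*-\mathbf 1$ to $x$, and $x^*-\mathbf 1\in\Phi^{(d+1)s}O_t$. By Lemma 7.2, $x^*-\mathbf 1+z$ is a one for all $0\le z\le\mathbf 1$. So $x^*$ is a descendant of $x$.

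The descendants of $x$ in each layer up to $t+S$ are connected by chains. To see this inductively, take two of them and join their parents by a chain of descendants. The common children of consecutive sites of this chain are ones, since there are no $-$ marks nearby. So they are descendants, and they connect the two given sites.

Finally, the descendants in layer $t+S$ are at distance $S$ from $x$. They lie in $O_{t+S}\setminus Z\subset\zeta_{t+S}$. ∎

**Proposition 7.6.** *Let $|c|\le1$ and $0<\sigma<1$. There is $\rho>0$ such that the following holds w.h.p. as $T\to\infty$ through multiples of $S$. If $\eta\ne\eta^-$ at time $T$ somewhere in $\{\nu\cdot X\ge(c+\sigma)T\}\cap B(0,3T)$, then $\eta=\eta^+$ at time $T$ on a ball $B(TY,\rho T)$ with $\nu\cdot Y=c$ and $\|Y\|\le C$.*

*Proof.* Assume that the bad set and the set of $+$ marks are $T$-good, and that $T$ is large. All paths and chains below stay within distance $CT$ of the origin. Write $\lambda(x)=\nu\cdot X(x)$, so that $|\lambda(x)|\le|x|$.

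*Step 1: a path of ones that avoids the defects.* Let $\hat Z=\bigcup_kE_k^{(\ell_k^{1.2})}$, with $E_k=\emptyset$ for $k<k_0$. Let $(E_k^+)$ be the decomposition of the $+$ marks. Alternating the pairs
$$(E_k^+,\ \ell_k)\quad\text{and}\quad\big(E_k^{(\ell_k^{1.2})},\ \ell_k^{1.25}\big)$$
gives a sparse family. Let $W$ be the closure of its union. By Lemmas 2.2 and 2.3, a directed path of $n$ sites has at most $n/2+CT^{5/8}$ sites in $W$.

By Lemma 2.1, a directed path of ones runs from the given disagreement down to time $0$. It therefore has a site outside $W$ with time between $T-\sigma T/4$ and $T-\sigma T/8$. A one of positive time outside $W$ is unmarked, so two of its parents are ones, and they are not both in $W$. We can thus continue from that site down to time $0$ along ones outside $W$.

Let $x^j$, $0\le j\le J$, be the sites of this continuation at the times $jS$, and put $m=T/S-J$. Then $\sigma T/8\le mS\le\sigma T/3$. Each $x^j$ lies outside $\hat Z$, so its distance to $Z$ exceeds $2S$.

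*Step 2: a chain at time zero.* Let $i$ minimize $\lambda(e_i)$ and let $i'$ maximize it. Use the frame (2.1) with index $i$. The $d$ steps $-f_j$, $j\ne i$, stay in the layer and do not increase $\lambda$. The step $-f_{i'}$ decreases $\lambda$ by at least $1/\sqrt d$.

The pairs $\big(E_k^{(\ell_k^{1.1})},3\ell_k^{1.1}\big)$, $k\ge k_0$, form a sparse family. By Lemma 2.3, the $f$-closure $Z'$ of $Z$ lies in $\hat Z$, so $x^0\notin Z'$. From a site outside $Z'$, at most one of the $d\ge2$ steps enters $Z'$.

Walk from $x^0$ for $\lceil20\sqrt d\,T\rceil$ such steps outside $Z'$, taking $-f_{i'}$ whenever possible. By Lemma 2.2, at least half of the steps are $-f_{i'}$. We obtain a chain in $\zeta_0$ from $x^0$ to a site with $\lambda\le-10T$.

*Step 3: moving the chain forward.* Apply both parts of Lemma 7.5 $J$ times. This gives a chain in $\zeta_{JS}$ that starts at $x^J$. Then apply the first part $m$ more times. Throughout, the initial site has $\lambda\ge-3T$ and the final site has $\lambda\le-9T$, so the endpoints stay far apart.

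The result is a chain in $G^m\zeta_{JS}$, in layer $T$, whose initial site has
$$\lambda\ge(c+\sigma)T-2mS>cT.$$
It therefore contains a site $a$ with $|\lambda(a)-cT|\le2$.

*Step 4: a ball without true zeros.* Suppose that a true zero $b$ in layer $T$ has $|a-b|\le m/2$. Apply Lemma 7.3 $m$ times, with $A=G^j\zeta_{JS}$ for $j=m-1,\dots,0$. Since $G^j\zeta_{JS}\subset\zeta_{(J+j)S}$, Lemma 7.4 shows that the two sites never coincide. If $h$ of the steps start at a true zero that is not clean, (7.1) gives
$$0<\frac m2+2Sh-2(m-h)\le-\frac m2+CS\sqrt T.$$
This is false for large $T$, because $m\ge\sigma T/(8S)$.

So $\eta=\eta^+$ in layer $T$ within distance $m/2$ of $a$. Within a layer, $|x-a|\le2\sqrt d\,\|X(x)-X(a)\|$. The proposition follows with $\rho=\sigma/(40\sqrt d\,S)$. ∎

### 7.4 Conclusion

*Proof of Theorem 3.1.* Let $w^-$ be the speed defined in Section 4 with the roles of $0$ and $1$ exchanged. Let $\nu$ be regular, and apply Proposition 7.6 with $c=w(\nu)$. The ball it provides contains a ball $B(TY',\rho T/2)$, where $Y'$ belongs to a fixed finite subset of $\{\nu\cdot Y=w(\nu)\}$. By Proposition 6.1, w.h.p. $\eta=\eta^+$ holds on none of these balls.

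Hence, w.h.p. along multiples of $S$,
$$\eta^{H_\nu}=\eta^-\quad\text{at time }T\text{ on }\{\nu\cdot X\ge(w(\nu)+\sigma)T\}\cap B(0,3T).$$
By monotonicity, the same holds for the trajectory whose initial zeros are exactly $H_{-\nu}$. Proposition 4.2 for $w^-$, with $M$ arbitrarily large, gives $w^-(-\nu)\ge-w(\nu)-\sigma$. Let $\sigma\to0$. By the density of regular directions, continuity and homogeneity,
$$w^-(-\theta)\ge-w(\theta)\quad\text{for all }\theta\in\mathbb R^d.\tag{7.2}$$

Now let $u$ solve (1.1). By (7.2), $\tilde u=-u$ is a subsolution of $\tilde u_t=w^-(-D\tilde u)$. Apply Proposition 5.1 to $u$, and its exchanged version to $\tilde u$. By monotonicity, w.h.p. $\eta_n\ge\xi^+$ on $n\mathcal K^+$ and $\eta_n\le\xi^-$ on $n\mathcal K^-$. The reverse inequalities follow from $\eta^-\le\eta_n\le\eta^+$ and Lemma 2.5. ∎

*Proof of Corollary 3.2.* Take $g=1-\|\cdot\|_A$, where $\|\cdot\|_A$ is the gauge of $A$. By uniqueness, $u-1$ is homogeneous of degree one in $(X,t)$. So $\max_Xu(X,t)=1-\mu t$ for some $\mu\ge0$.

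If $\mu t<1$, then $u>0$ on an open set of points later than $t$. Theorem 3.1 and Lemma 2.5 give $\tau_n>nt$ w.h.p. If $\mu t>1$, they give $\tau_n\le nt$ w.h.p., since Lemma 2.1 confines all disagreements to a ball of radius $O(n)$.

It remains to show that $\mu>0$. Suppose that $\eta^{nA}\ne\eta^-$ at a site $x$ of time $Ln$, where $L$ is a fixed integer. As in Lemma 2.3, for each $i$ there is a directed path of disagreements from $x$ to $nA$ that takes the step $-e_i$ only from children of ones of $\eta^-$. By Lemmas 2.2 and 2.3, w.h.p. this forces
$$x_i\le C_An+\frac{Ln}{2(d+1)}+o(n)$$
for every $i$, where $C_A$ does not depend on $L$. Summing over $i$ gives a contradiction for $L>2(d+1)C_A$. So $\tau_n\le Ln$ w.h.p., and $\mu>0$. The limit is $1/\mu$. ∎

## 8 Remarks

Equality holds in (7.2). Otherwise Proposition 5.1 would make one trajectory equal to both $\xi^+$ and $\xi^-$ on a macroscopic region, contrary to Lemma 2.5.

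Without noise, $H_\nu$ advances at the speed $w_0(\nu)$ given by the second largest of $0,-\nu_1,\dots,-\nu_d$. A fixed window contains no marks with probability tending to one as $q\to0$. So Proposition 4.2, applied to both phases, shows that $w\to w_0$. In $\mathbb R^d$ we have $w_0(-e_1-e_2)=1$ and $w_0(-e_1)=w_0(-e_2)=w_0(e_1)=0$. Hence $w$ is neither convex nor concave for small $q$.

We have not tried to optimize $\kappa$. For $d=2$ the rule is symmetric in $0$ and $1$, so the theorem also holds with $p$ and $q$ exchanged.

The theorem does not cover comparable error rates, and in particular not $p=q$. Sections 4 to 6 apply to all small $p$ and $q$, so the only missing step is (7.2). Our proof of it needs a thin connection between ones to thicken before an error cuts it, and this fails when the two kinds of error are equally frequent.

## Appendix A. Proof of Lemma 2.4

We follow the island construction of [9]. Put $F_{k_0}=F$ and
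$$F_{k+1}=\{x\in F_k:\ \ell_k<|x-y|\le\ell_{k+1}/4\text{ for some }y\in F_k\}.$$
The sets $E_k=F_k\setminus F_{k+1}$ have the required separation.

A *witness* of level $k_0$ for $x$ is the set $\{x\}$. A witness of level $k+1$ for $x$ is the union of level-$k$ witnesses for $x$ and for some $y$ with $\ell_k<|x-y|\le\ell_{k+1}/4$. By induction, a witness of level $k$ lies within distance $\ell_k/3$ of $x$. It consists of $2^{k-k_0}$ sites at mutual distances greater than $\ell_{k_0}/3$. If $x\in F_k$, then some witness of level $k$ for $x$ is contained in $F$.

Let $N_k$ be the number of such witnesses, and put $P_k=N_k\,\ell_{k_0}^{-\gamma2^{k-k_0}}$. Then $\mathbb P(x\in F_k)\le P_k$ and $P_{k+1}\le\ell_{k+1}^{d+1}P_k^2$. Since $\gamma\ge3(d+1)$, induction gives $P_k\le\ell_k^{-\gamma}$. In particular $\bigcap_kF_k$ is almost surely empty. ∎
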